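# Infinite Spin in Finite Time in the Planar $N$-Body Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The problem of Painlevé and Wintner asks whether gravitating bodies can make infinitely many revolutions on their way to a total collision. It is now known that they cannot. We show that infinite spin does occur at the other kind of singularity, where bodies reach infinity in finite time without colliding. For every $N\ge5$ and an open set of masses containing the equal masses, we construct planar solutions that become asymptotically collinear while their line revolves infinitely often before the singular time. In fact the direction of the line can follow any prescribed continuous path. By a theorem of Saari, four bodies cannot do this. The main tool is a steering theorem for near triple collisions of Euler type. No symmetry, small mass or numerical computation is used.

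## 1. Introduction

Let $N$ positive masses move in the plane $\mathbb C$ under Newton's equations
$$\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{|q_j-q_i|^3},\qquad i=1,\dots,N.$$
With $q_c$ the center of mass, put
$$I=\sum m_i|q_i-q_c|^2,\qquad \mathcal Q=\sum m_i(q_i-q_c)^2 .$$
Then $|\mathcal Q|=I$ exactly for collinear configurations, and $\frac12\arg\mathcal Q$ is the direction of the long axis of the configuration.

Suppose a solution ends at a finite time $t^*$. By von Zeipel's theorem [7], either the positions converge, which is a *collision singularity*, or $I\to\infty$, which is a *non-collision singularity*.

The problem of infinite spin was raised for total collisions [16, p. 283]. X. Yu [19] excluded infinite spin in the plane for isolated central configurations of low degeneracy. Moeckel and Montgomery [10] excluded it for all isolated ones. Recently Wang and G. Yu [15] excluded it at every collision singularity, in every dimension.

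This leaves the non-collision singularities. Following the collinear model of Mather and McGehee [5], examples were found by Xia [17], Gerver [2], Xue [18], and Gerver, Huang and Xue [3]. In these examples the bodies recede along a line or in a symmetric polygon. For four bodies, Saari [13] proved that the motion must approach a fixed line, and such asymptotic directions are used in recent work on the improbability of singularities [12]. As far as we know, it has been open whether any singular solution can spin infinitely often.

We prove that this happens for every $N\ge5$. Suppose five of the masses are nearly equal, the others being arbitrary. Then **for every continuous function $\varphi:[0,\infty)\to\mathbb R$ there is a non-collision singularity for which $\mathcal Q/I$ is asymptotic to $e^{2i\varphi}$, after a change of time** (Theorem 5.1). The choice $\varphi(s)=s$ gives infinitely many revolutions in finite time. By [13, 15], five is the least number of bodies for which infinite spin is possible.

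In our solutions a tight binary travels among three single bodies. At each arrival the triple almost collapses, and a much tighter and faster binary is thrown out. We show that its line of departure can be chosen freely within a fixed angle of its line of arrival. We then choose the order of visits so that these small turns accumulate.

Acceleration by near triple collisions, and the use of nested neighborhoods of collision orbits, go back to [5, 17]. A binary shuttling between two single bodies appears in [3], near the isosceles problem and the Lagrange configuration. We work near the Euler configuration, whose spiraling has been exploited in the three-body problem by Moeckel [9]; see also [11]. The new ingredients are a definite formula for the rotation of orbits near the Euler parabola, a linking argument that turns this formula into steering, and an argument that removes all binary collisions.

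Sections 2 and 3 contain the preliminaries and the three-body results. Section 4 proves the steering theorem, and Section 5 the main theorem. Section 6 lists some questions. The two appendices prove the three-body lemmas.

## 2. Preliminaries

### 2.1 Euler central configurations

Fix an ordered triple of bodies. Let $x\in\mathbb C^2$ be its configuration relative to its center of mass, in coordinates orthonormal for the mass inner product. Write $r=|x|$, and let $U$, $H$, $c$ be its force function, energy and angular momentum.

Let $\sigma_E\in\mathbb R^2$ be the unit Euler configuration, placed on the real axis in the given order. Let $\sigma_\perp\in\mathbb R^2$ be a unit vector orthogonal to it. For $\zeta=\zeta_1+i\zeta_2$,
$$U(\sigma_E+\zeta\sigma_\perp)=U_0\Big(1+\tfrac a2(2\zeta_1^2-\zeta_2^2)+O(|\zeta|^3)\Big).$$
Here $a$ is the ratio of the eigenvalues, on $\sigma_\perp$ and on $\sigma_E$, of the operator $u_i\mapsto\sum_j m_j(u_i-u_j)/r_{ij}^3$.

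The triple is *spiraling* if $a>9/8$. For unit masses at $-1,0,1$ the eigenvalues are $3$ and $5/4$, so $a=12/5$. Thus every ordered triple of nearly equal masses is spiraling. **All triples below are assumed to be spiraling.** Put
$$k=\tfrac12\big(1+\sqrt{9+16a}\big)>3,\qquad \omega_0=\tfrac12\sqrt{8a-9}>0 .$$

### 2.2 Invariant manifolds

Let $y$ denote the positions and velocities of the center of mass of the triple and of the remaining bodies. These positions are assumed distinct. Then $\ddot x=\nabla U(x)+f(x,y)$, where $f=O(|x|)$ is analytic near $x=0$.

Following McGehee [6], put $\rho=\sqrt r$, $\sigma=x/r$, $V=\rho\dot x$, $\nu=\langle\sigma,V\rangle$ and $dt=\rho^3d\tau$. We obtain the analytic system
$$\rho'=\tfrac12\nu\rho,\quad \sigma'=V-\nu\sigma,\quad V'=\tfrac12\nu V+\nabla U(\sigma)+\rho^4f(\rho^2\sigma,y),\quad y'=O(\rho^3).$$
Put $h=rH=\frac12|V|^2-U(\sigma)$ and $\kappa=\sigma\wedge V=c/\rho$. On $\rho=h=0$ we have the zero-energy three-body problem modulo scaling. We call this the *limit flow*.

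There are manifolds of rest points
$$E^\pm(\theta,y):\quad \rho=0,\quad \sigma=e^{i\theta}\sigma_E,\quad V=\pm\nu_0\sigma,\qquad \nu_0=\sqrt{2U_0}.$$
In units of $\nu_0$, the normal exponents at $E^+$ are as follows. Those at $E^-$ are their negatives.

| direction | $\rho$ | $h$ | $\kappa$ | collinear shape | transverse shape |
|---|---|---|---|---|---|
| exponents | $\frac12$ | $1$ | $-\frac12$ | $\frac{k-1}2,\ -\frac k2$ | $-\frac14\pm\frac i2\omega_0$ |

We use two standard facts.

**(N) Normal form** [1, 4]. Near a rest point there are smooth coordinates $(A,B,\theta,y)$ in which
$$A'=(\mathbf A+o(1))A,\qquad B'=(\mathbf B+o(1))B,\qquad (\theta,y)'=O(|A||B|).$$
Here $\mathbf A$ and $\mathbf B$ are the unstable and stable parts of the linearization, and $o(1)$ is small with the size of the coordinate block. An orbit that stays in the block for a long time ends near $B=0$, and its coordinates $(\theta,y)$ change little.

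At $E^+$ we take $A=(\rho,h,u)$. At $E^-$ we take $A=(\kappa,u,s)$, where the first coordinate agrees with $\sigma\wedge V$ on $\rho=0$. In both cases $u$ is the unstable collinear coordinate, and $s\in\mathbb R^2$ is the transverse one.

**(A) Analytic dependence.** An *ejection* is a solution that tends to some $E^+(\theta,y)$ in backward time. It emerges from a triple collision with *axis* $e^{i\theta}$. By the analytic unstable manifold theorem with parameters, the ejections with a given collision instant form an analytic manifold. Local coordinates on it are $\theta$, $y$, the initial energy $H$, and the value $\xi$ of $\zeta_1$ when $r$ reaches a small fixed $r_0$. In the isolated three-body problem every ejection is collinear, since the collinear subproblem already has all three unstable directions.

Suppose some bodies are at distances of order $1/\varepsilon$ from the rest and from each other, with speeds $O(1/\varepsilon)$. In the variables $\varepsilon q_i,\varepsilon\dot q_i$ for those bodies, the equations are analytic at $\varepsilon=0$, and their forces on the rest are $O(\varepsilon^2)$. So on bounded time intervals an ejection differs by $O(\varepsilon^2)$ from the one with those bodies deleted. The same statements hold in reverse time at $E^-$.

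### 2.3 Estimates for a binary

Consider bodies 2 and 3, with total mass $m$, center of mass $q_b$ and separation $q=q_3-q_2$. Their collisions are regularized by Levi-Civita's substitution $q=z^2$. Write $\ddot q=-mq/|q|^3+p$ and
$$E=\tfrac12|\dot q|^2-\frac m{|q|},\qquad \ell=q\wedge\dot q,\qquad L=-i\ell\dot q-\frac{mq}{|q|},\qquad \varpi=\arg(-L).$$
Direct differentiation gives
$$\dot E=\dot q\cdot p,\qquad \dot\ell=q\wedge p,\qquad \dot L=-i(q\wedge p)\dot q-i\ell p,$$
and we also have $q\wedge L=-\ell\,(q\cdot\dot q)$.

While $E$ stays in a compact subset of $(-\infty,0)$, both $|q|$ and $|q||\dot q|$ are bounded. A body at a large distance $R$ then contributes $O(R^{-3})$ to $\dot E,\dot\ell,\dot L$, and $O(R^{-2})$ to the acceleration of $q_b$. A continuity argument gives the following.

**(F) Free flight.** Suppose that on a time interval the distances between the clusters exceed a large $R_0$ and grow at least linearly away from their minima. Then $E,\ell,L$ and the cluster velocities vary by $O(1/R_0)$.

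Suppose also that $|L|$ is bounded below, and that a body lies in the direction $\chi$ modulo $\pi$. Its torque $q\wedge p$ is $O(|q|\,|q\wedge e^{i\chi}|R^{-3})$. By the formula for $q\wedge L$, its contribution to $|\dot\ell|+|\dot\varpi|$ is
$$O\big((|\ell|+|\varpi-\chi|)R^{-3}\big).\tag{2.1}$$

When $\varpi$ is near $0$, the zeros of $\operatorname{Re}z$ are simple in regularized time. We then define the *phase* as a continuous argument
$$\Phi=\arg\Big(\operatorname{Re}(\bar z\dot q/2)+i\sqrt{|E|/2}\,\operatorname{Re}z\Big).$$
It increases through a multiple of $\pi$ at each zero of $\operatorname{Re}z$. For unperturbed motion it gains $\pi$ in each period.

## 3. Three-Body Orbits near Triple Collision

### 3.1 Collinear orbits

Consider the isolated collinear problem for a pair and an outer body at distance $R$ from the pair's center of mass. Call an ejection *escaping* if only the pair has further collisions and $\dot R$ has a positive limit $w$.

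**Lemma 3.1.**

(a) *One of the two zero-energy branches of the unstable manifold of $E^+$ is escaping. Let $\Gamma$ be its time reverse.*

(b) *For $H<0$ and small $\eta'>0$ there is a compact interval of $\xi$ on which the ejections of energy $H$ are escaping. On it $w$ is continuous, lies in $[1-\eta',1+\eta']$, and takes the two extreme values at the endpoints.*

(c) *For large $R_0$, the incoming zero-energy states with $|E|R=R_0$ form, modulo scaling, a circle parametrized by $\Phi\bmod\pi$. Choose $R_0$ so that $\Gamma$ crosses it at a phase $\Phi_*\in(0,\pi)$, and let $n_\Gamma$ be the number of later collisions of the pair on $\Gamma$. An orbit starting at a phase $\Phi\ge\Phi_*$ has at least $n_\Gamma-\lfloor\Phi/\pi\rfloor$ collisions of the pair before any other collision.*

The proof is in Appendix B.

### 3.2 Orbits near the Euler parabola

In the limit flow, the unstable manifold of $E^-(0)$ has dimension four. Its nonconstant orbits form a 3-sphere $\mathcal S$, which we identify with a small sphere $\{B=0,\ |A|=\text{const}\}$.

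The strong unstable manifold, with exponents $\frac12$ and $\frac k2$, cuts out a circle $\mathcal C\subset\mathcal S$. Along $\mathcal C$ the pair $(\kappa,u)$ winds once around $0$. This circle contains the homographic parabola $P$ with $c>0$, which rotates through $2\pi$ and tends to $E^+(2\pi)$.

**Lemma 3.2.** *The orbits in $\mathcal S$ that follow $P$ and tend to the circle of rest points $E^+$ form a smooth disc $\Sigma$ near $P$, transverse to $\mathcal C$. Their total rotation angle $\Delta$ has a strict local maximum $2\pi$ at $P$.*

The proof is in Appendix A. The level curves of $\Delta$ near $P$ therefore link $\mathcal C$. We express this as follows.

**Corollary 3.3.** *There is $\delta_0>0$, depending only on the three masses, with the following property. For $-\delta_0<\delta<0$ there is a continuous map $g=(g_1,g_2):\mathcal S\to\mathbb R^2$ such that:*

- *its zero set is the compact set $Z=\{\Delta=2\pi+\delta\}$ in the interior of $\Sigma$;*
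- *near $Z$, $g_1$ is a defining function of $\Sigma$, and $g_2=\Delta-2\pi-\delta$ on $\Sigma$;*
- *$g$ has winding number $\pm1$ along $\mathcal C$.*

**Proof.** Shrink $\Sigma$ and take a box $\Sigma\times[-1,1]$ that meets $\mathcal C$ in $\{P\}\times[-1,1]$. Put $\delta_0=2\pi-\max_{\partial\Sigma}\Delta$. On the box define $g(o,t)=(t,\Delta(o)-2\pi-\delta)$.

On the boundary of the box, $g$ avoids the ray $\{0\}\times[0,\infty)$. The complement of this ray is homeomorphic to $\mathbb R^2$, so Tietze's theorem extends $g$ to the rest of $\mathcal S$ with values off the ray. Along $\mathcal C$ the map crosses the ray exactly once, at $P$. $\square$

## 4. Steering at a Triple Collision

Let $\gamma$ be an ejection of the triple $(1,2,3)$ at time $0$ and at the point $X$. Let $Y$ be the position of body 4 at that instant. We say that $\gamma$ is *aimed at body 4* if:

1. the angle $\delta$ from $Y-X$ to the axis satisfies $0<|\delta|<\delta_0$;
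2. none of the bodies $5,\dots,N$ lies on the line $XY$;
3. the velocity of body 4 relative to the center of mass of the triple is not parallel to that line.

Put $m=m_2+m_3$ and $\mu=m/m_1$. The *ideal flight* is the segment of configurations
$$q_2=q_3=X+t(Y-X),\qquad q_1=X-\mu t(Y-X),\qquad 0\le t\le1,$$
with all other bodies fixed.

**Theorem 4.1.** *Let $\gamma$ be aimed at body 4 and collision-free on $(0,T]$. For large $K$ there are ejections $\gamma_K$ of the triple $(2,3,4)$, with collision instants $t_K\to0$, that are collision-free on $(t_K,T]$ and satisfy the following.*

(a) *$\gamma_K\to\gamma$ uniformly on compact subsets of $(0,T]$, together with the velocities.*

(b) *The collision configuration of $\gamma_K$ tends to the end $t=1$ of the ideal flight, and its axis tends to the direction of $Y-X$.*

(c) *For each $\varepsilon>0$ there is $t'>0$ such that, for large $K$, the configurations of $\gamma_K$ on $(t_K,t']$ lie within $\varepsilon$ of the ideal flight.*

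Thus on $\gamma_K$ the binary flies from $Y$ to $X$ and meets body 1, after which the motion follows $\gamma$. Time will be reversed at the end of Section 5.

**Proof.** After a translation, a rotation and possibly a reflection, $X=0$, $Y>0$ and $\delta<0$. Let $y_*$ be the value of $y$ for $\gamma$ at time $0$, and let $v_*$ be the velocity of body 4 there.

Put $\Lambda=K^2$. *Large units* are obtained by multiplying lengths by $\Lambda$ and times by $K^3$, so that velocities are divided by $K$. We fix constants $0<\eta'\ll\eta\ll1$, then a small $\beta>0$, and then let $K\to\infty$. Collisions of bodies 2 and 3 are regularized until Step 6.

### Step 1. A family of ejections

Eject $(2,3,4)$ from $Y$ with axis $e^{i\theta}$, shape parameter $\xi$, and center-of-mass velocity $-mK/(m+m_4)$. Give bodies $5,\dots,N$ their data from $y_*$. Start body 1 at $-\mu Y+d$. Determine the velocity of body 1 and the energy of the triple by requiring the total momentum and total energy to equal those of $\gamma$.

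In large units the velocity of body 1 tends to $\mu$, and the energy of the triple tends to
$$H_0=-\frac{m^2}{2}\Big(\frac1{m+m_4}+\frac1{m_1}\Big)<0.$$
The parameters range over a four-dimensional box: $\xi$ lies in the interval of Lemma 3.1(b) for $H_0$, $|\theta|\le\eta'$, and $|\operatorname{Re}d|,|\operatorname{Im}d|\le\eta$.

By (A), the triple first follows an isolated escaping ejection. By (F), the binary then flies to the left with velocity $-1+O(\eta')+o(1)$ in large units, except near the ends of the flight. Condition 2 keeps the bodies $5,\dots,N$ at distance of order $\Lambda$.

Stop the flight at the *entrance*, the first time at which
$$|E|\operatorname{Re}(q_b-q_1)=R_0 .$$
Here $R_0$ is large and chosen as in Lemma 3.1(c) for the triple $(1,2,3)$. This crossing is transverse.

At the entrance, record the velocity $v_4$ of body 4 in the original units, the angular momentum $c$ of $(1,2,3)$ in large units, and the phase $\Phi$. Start with $\operatorname{Re}z>0$ at the ejection, and normalize $\Phi$ so that $\lfloor\Phi/\pi\rfloor$ counts the zeros of $\operatorname{Re}z$ so far. By (F), uniformly on the box,
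$$\begin{aligned}
v_4/K&\to\tfrac{m}{m+m_4}\big(w(\xi)e^{i\theta}-1\big),\\
c/\Lambda&\to C_1\operatorname{Im}d+O(|w-1|+|\theta|),\\
\Phi/\Lambda&\to\Phi_0-C_2\operatorname{Re}d+O(|w-1|+|\theta|),
\end{aligned}\tag{4.1}$$
with constants $C_1\ne0$ and $C_2>0$. The last line is $\pi$ times the flight time divided by the Kepler period.

Choose $\Phi_K\equiv\Phi_*\pmod\pi$ with $\Phi_K/\Lambda\to\Phi_0$, and put
$$F=(v_4-v_*,\ c,\ \Phi-\Phi_K).$$
By (4.1), each of the four real components of $F$ has opposite signs on one pair of opposite faces. So $F$ has degree $\pm1$ at $0$.

Choose a connected component $\mathcal O$ of the set
$$\{|v_4-v_*|<\beta,\ |c|<\beta,\ \Phi>\Phi_K-\beta\}$$
in the open box on which this degree is nonzero. Put $\mathcal D=\mathcal O\cap\{\Phi<\Phi_K+\beta\}$. Then $\deg(F,\mathcal D,0)\ne0$.

On $\overline{\mathcal O}$ we have $w\to1$ and $\theta\to0$. By conservation of momentum and energy, the energy of $(1,2,3)$ at the entrance is bounded in the original units, so it tends to zero in large units. On $\overline{\mathcal D}$ we also have $d\to0$, and at the entrance
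$$y=y_*+O(|v_4-v_*|)+o(1).\tag{4.2}$$

### Step 2. Transverse estimates

Work in large units on $\overline{\mathcal O}$. Put
$$R_1=q_b-q_1,\qquad R_4=q_4-q_b,\qquad \chi_j=\arg R_j,\qquad D_j=|\ell|+|\varpi-\chi_j| .$$
Split the flight at its midpoint. On the half nearer to body $j$, let $c_j$ be the angular momentum of the triple formed by $j$ and the binary, evaluated at the outer end of that half. Thus $c_1=c$.

The other bodies exert a torque $O(|R_j|^2\Lambda^{-3})$ on this triple. Its angular momentum is a fixed positive combination of $\ell$ and $|R_j|^2\dot\chi_j$. Together with (2.1), this gives
$$|\dot\chi_j|\le C\frac{|c_j|+|\ell|}{|R_j|^2}+\frac C{\Lambda^2},\qquad |\dot\ell|+|\dot\varpi|\le C\frac{D_j}{|R_j|^3}+\frac C{\Lambda^3}.\tag{4.3}$$
The integral of $|R_j|^{-2}$ is bounded and the flight lasts $O(\Lambda)$. By Gronwall's inequality, on this half
$$\sup D_j+\operatorname{Var}\chi_j+\operatorname{Var}\varpi\le C\big(\inf D_j+|c_j|+\Lambda^{-1}\big).\tag{4.4}$$

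At the start of the flight, (A) gives $D_4,c_4=O(\Lambda^{-2})$ and $\varpi=\theta+O(\Lambda^{-2})$. Hence $\ell,\varpi\to0$ at the midpoint. There $\chi_1\to0$ as well, since $c$ is bounded and $\dot R_1$ is asymptotically real. Applying (4.4) to the second half, we obtain at the entrance
$$|\ell|+|\varpi|+|\chi_1|\le C|c|+o(1).\tag{4.5}$$

### Step 3. There is no exact triple collision

For small $\beta$, the orbits from $\overline{\mathcal D}$ follow $\Gamma$ into a block around $E^-(0,y_*)$. They arrive with $|A|\le C\beta+o(1)$. We claim that $A\ne0$.

Otherwise the orbit tends to $E^-$, and (A) gives $D_1,c_1=O(\Lambda^{-2})$ at the entrance. By (4.3) and (4.4), at the midpoint both $\dot R_1$ and $\dot R_4$ have components $O(\Lambda^{-1})$ normal to $e^{i\varpi}$. In the original units these components are $O(1/K)$.

The velocity of body 4 relative to the center of mass of $(1,2,3)$ is a fixed linear combination of $\dot R_1$ and $\dot R_4$. In the original units it changes by $o(1)$ between the midpoint and the entrance. Since $\varpi\to0$ at the midpoint, this contradicts condition 3 and (4.2) when $\beta$ is small.

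### Step 4. The passage near $E^-$

All orbits from $\overline{\mathcal D}$ therefore leave the block. Their exit values of $A$ define a continuous map $\Pi:\overline{\mathcal D}\to\mathcal S$. By (N), the exit values of $B$, $\theta$ and $y-y_*$ are as small as we please if $\beta$ is small and $K$ is large.

Let $\partial'$ be the part of $\partial\mathcal D$ on which $(c,\Phi-\Phi_K)$ lies on the boundary of $[-\beta,\beta]^2$. We claim the following, for small $\beta$ and large $K$.

(i) $\Pi(\partial')$ lies in any prescribed neighborhood of $\mathcal C$.

(ii) On $\partial'$, the maps $(\kappa,u)\circ\Pi$ and $(c,\pm(\Phi-\Phi_K))$ are linearly homotopic without zeros, for a fixed choice of sign.

By compactness it suffices to check these claims for the limits of the entrance states as $K\to\infty$. These are states of the limit flow satisfying (4.5) without the error term.

If $c\ne0$, then $\kappa$ keeps the sign of $c$. If $c=0$, the state is collinear by (4.5). On the collinear surface $E^-$ is a saddle, so the sign of $u$ is determined by the side of $\Gamma$ on which the state lies. This proves (ii).

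For (i), divide the displacement from $\Gamma$ by $\beta$ and let $\beta\to0$. By (4.5), every limiting vector either has nonzero $c$-component, or is collinear and transverse to $\Gamma$. Under the linearized flow along $\Gamma$, its $A$-component grows at rate at least $\frac12$. Outside the cone $|s|<|(\kappa,u)|$ the growth rate is at most $\frac14+o(1)$, so the vector enters this cone. For small $\beta$ the orbit itself then enters the cone.

In a small block the cone is forward invariant, and $|(\kappa,u)|$ grows in it at a rate greater than $\frac25$. So the exit points accumulate, as $\beta\to0$, only at points whose backward orbits converge to $E^-$ at rate at least $\frac25$. Those points lie on $\mathcal C$, which proves (i).

Near $\mathcal C$, the map $g$ of Corollary 3.3 is homotopic without zeros to $(\kappa,u)$, up to a reflection. On the rest of $\partial\mathcal D$ we have $v_4\ne v_*$. Therefore
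$$\deg\big((v_4-v_*,\ g\circ\Pi),\ \mathcal D,\ 0\big)\ne0 .\tag{4.6}$$

### Step 5. The passage near $E^+$

Fix a block around $E^+(\delta,y_*)$. Take a small open neighborhood $\mathcal N$ of $Z$, with closure disjoint from $\mathcal C$, whose orbits reach this block after a fixed $\tau$-time. This choice is made before that of $\beta$. Let $u^+,\theta^+$ be the coordinates $u,\theta$ on arrival.

In the limit flow, $u^+$ is a defining function of $\Sigma$, and we may assume that it has the sign of $g_1$. On $\Sigma$ we have $\theta^+-\delta=g_2$. So the linear homotopy between $g$ and $(u^+,\theta^+-\delta)$ vanishes only on $Z$.

The true orbits are uniformly close to those of the limit flow for this fixed time. By (4.6) and excision, the map
$$(v_4-v_*,\ u^+,\ \theta^+-\delta),$$
now computed on the true orbits, has nonzero degree on $\mathcal D'=\mathcal D\cap\Pi^{-1}(\mathcal N)$.

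Let $|u|=\eta_1$ be the sides of the block. Choose $r_1$ small enough that $\gamma$ reaches $r=r_1$ inside the block, at $u=u_*$ with $|u_*|<\eta_1$. Follow each orbit until $|u|=\eta_1$ or $r=r_1$, and let $\hat u$ be the final value of $u$. Energy conservation gives $|h|\le Cr_1$, so for small $r_1$ there is no other exit. Both exits are transverse, so $\hat u$ is continuous.

At points of $\partial\mathcal D'$ where $v_4=v_*$ and $\theta^+=\delta$, the number $|u^+|$ is bounded below. Since $\rho,h\to0$ on arrival, such an orbit leaves through $|u|=\eta_1$ with the sign of $u^+$. We may therefore replace $u^+$ by $\hat u-u_*$ without changing the degree. This gives an ejection $\gamma_K$ with
$$v_4=v_*,\qquad \theta^+=\delta,\qquad \hat u=u_* .$$

Its time in the block tends to infinity with $K$. By (N) and (4.2), every limit of its states at $r=r_1$ lies on the unstable manifold of $E^+(\delta,y_*)$. Such a limit has the same $\rho$, $u$ and total energy as $\gamma$. These determine the point, because the derivative of the total energy with respect to $h$ is $r_1^{-1}+O(1)$.

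Shift time so that $\gamma_K$ and $\gamma$ reach $r_1$ together. Then (a) holds. The flight and the passage near $E^-$ take time $o(1)$, and the expansion to a small radius $r$ takes time $O(r^{3/2})$. Hence $t_K\to0$. Statements (b) and (c) follow from Step 1 and from the same bounds.

### Step 6. Removal of binary collisions

Put $J=\lfloor\Phi_K/\pi\rfloor+n_\Gamma$. Before $\gamma_K$ reaches the block at $E^-$, the function $\operatorname{Re}z$ has exactly $J$ zeros. Afterwards the triple stays near the Euler shape until it follows $\gamma$. So a collision can occur only at one of these $J$ zeros.

In the full analytic manifold of ejections of $(2,3,4)$ with axis near $1$, let $\mathcal W$ be the open set on which the first $J$ zeros of $\operatorname{Re}z$ exist, are simple, and precede any other collision. Let $f_j$ be the value of $\operatorname{Im}z$ at the $j$th zero. It is analytic on $\mathcal W$. We show that no $f_j$ vanishes identically on the component of $\mathcal W$ containing $\gamma_K$.

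*First we move body 1 to infinity within this component.* By (4.5), the entrance states from $\overline{\mathcal O}$ lie within $C\beta+o(1)$ of collinear zero-energy states with phase at least $\Phi_K$. Those with $\Phi\ge J\pi$ have already had $J$ zeros. The others lie near a fixed compact family to which Lemma 3.1(c) applies. Hence $\overline{\mathcal O}\subset\mathcal W$ for small $\beta$.

The degree of $F$ on $\mathcal O$ over $(0,0,t)$ is nonzero at $t=0$ and zero for large $t$. So some boundary point of $\mathcal O$ maps to this half-line. By (4.1) it lies on the face $\operatorname{Re}d=-\eta$. At that point the first $J$ zeros occur while body 1 is still at a distance of order $\Lambda$.

Now move the initial position of body 1 to the left, keeping all other ejection data fixed. By (F) we remain in $\mathcal W$. In the limit we obtain an ejection $\gamma^0$ of the remaining $N-1$ bodies, with $J$ simple zeros before some time $T_0$.

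*Next we use body 1 as a probe.* Keep $K$ fixed. Let body 1 travel with speed $1/\varepsilon$ along a line $\{x:n\cdot x=b\}$, where $|n|=1$ and $b$ is large, and let it pass the other bodies at a time $t$ shortly before the $j$th zero.

For small $\varepsilon$ this is a small perturbation of $\gamma^0$, and it lies in the same component of $\mathcal W$. Indeed, we can delay the passage until $T_0+1$, so that body 1 stays far away. We can then change its position and velocity to those of the previous paragraph while keeping it far away.

Integrating its force along the line shows that the passage changes the velocity of body $i$ by
$$\frac{2m_1\varepsilon\,n}{b-n\cdot q_i(t)}+o(\varepsilon).$$
Outside any fixed interval around $t$ its force is $O(\varepsilon^2)$. Regard $f_j$ as a function of the state of the $N-1$ bodies at time $t$. If it vanished on our component, the term of first order in $\varepsilon$ would give
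$$\sum_{i\ne1}\frac{n\cdot\nabla_{\dot q_i}f_j}{b-n\cdot q_i(t)}=0$$
for all $n$ and all large $b$.

For generic $n$ the poles in $b$ are distinct. Hence $\nabla_{\dot q}f_j=0$ along an arc of $\gamma^0$. Since $f_j$ is constant along orbits, $\frac d{dt}\nabla_{\dot q}f_j=-\nabla_qf_j$, and so $df_j=0$. This is impossible, because $\operatorname{Im}z$ is a regular coordinate on the section $\operatorname{Re}z=0$ of the regularized phase space.

Thus an arbitrarily small perturbation of $\gamma_K$ among ejections makes every $f_j$ nonzero. It is then collision-free on $(t_K,T]$, and (a), (b), (c) still hold. $\square$

## 5. Resolving the Problem of Infinite Spin

**Theorem 5.1.** *There is a neighborhood $\mathcal M$ of $(1,1,1,1,1)$ with the following property. Let $N\ge5$, let $(m_1,\dots,m_5)\in\mathcal M$, and let the other masses be arbitrary positive numbers. Let $\varphi:[0,\infty)\to\mathbb R$ be continuous. Then the planar $N$-body problem has a collision-free solution on a finite interval $[0,t^*)$ such that, for some increasing homeomorphism $s:[0,t^*)\to[0,\infty)$,*
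$$I(t)\to\infty,\qquad \frac{\mathcal Q(t)}{I(t)}-e^{2i\varphi(s(t))}\to0\qquad\text{as }t\to t^* .$$
*In particular, there are non-collision singularities at which the long axis of the configuration makes infinitely many revolutions.*

### 5.1 The choice of targets

Call the first five bodies *active*. At an ejection of three of them, the active bodies occupy three points: the collision point $X$, the chosen target $Y$, and a third point $Y'$. Put
$$e=Y-X,\qquad \omega=\frac{Y'-X}{Y-X}=\omega_1+i\omega_2 .$$

An Euler configuration can be read from either end. Suppose the unoriented angle between its axis and the line $XY$ is less than $\delta_0$, where $\delta_0$ is now the minimum over all ordered active triples. Then we can relabel the bodies as in Section 4. The conditions $\delta\ne0$, 2 and 3 hold after an arbitrarily small perturbation among ejections, because $\theta$ and $y$ are coordinates in (A). So Theorem 4.1 applies.

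After the ideal flight the collision is at $Y$, with axis parallel to $e$, and one body has recoiled to $X-\mu e$. Put $\lambda=1+\mu$, which is close to $3$. The next target is either the recoiled body (*return*) or the body at $Y'$ (*switch*). These choices give
$$\mathsf R:\ (\omega,e)\mapsto\Big(\frac{1-\omega}\lambda,\,-\lambda e\Big),\qquad \mathsf S:\ (\omega,e)\mapsto\Big(\frac\lambda{1-\omega},\,(\omega-1)e\Big).$$
A return does not turn the line of flight. A switch turns it by $\arg(1-\omega)$ modulo $\pi$, and is permitted when this angle is smaller than $\delta_0$ in absolute value. Both moves multiply $|e|^2|\omega_2|$ by $\lambda$.

A word $W$ in these moves acts by a real Möbius map on $\omega$, and multiplies $e$ by a real affine function $j_W(\omega)$. We have $j_W'/j_W=-W''/(2W')$. Call $W$ *safe at* $x\in\mathbb R$ if, starting from $x$, it never applies $\mathsf S$ at the point $1$.

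If $W$ is safe at $\omega_1$, then as $\omega_2\to0$ all its turning angles and all intermediate imaginary parts are $O(\omega_2)$. Moreover
$$W(\omega)=W(\omega_1)+i\omega_2W'(\omega_1)+O(\omega_2^2),\qquad \Theta_W=\omega_2\frac{j_W'}{j_W}(\omega_1)+O(\omega_2^2),\tag{5.1}$$
where $\Theta_W$ is the total turning angle.

**Lemma 5.2.** *Let $\lambda=3$ and $x\in[-1,1]$. There is a word $W$, safe at $x$, with $|W(x)|<1$, that satisfies any prescribed one of*
$$|W'(x)|>2,\qquad |W'(x)|<\tfrac12,$$
*and any prescribed one of*
$$(j_W'/j_W)(x)>1,\qquad (j_W'/j_W)(x)<-1 .$$

**Proof.** The matrix of $\mathsf S$ has trace $1$ and determinant $3$. The ratio $\alpha$ of its eigenvalues satisfies $\alpha+\alpha^{-1}=-5/3$. So $|\alpha|=1$ and $\alpha$ is not a root of unity. Hence $\mathsf S$ is an irrational rotation of the hyperbolic plane, and its positive powers are dense in a rotation group $G_0$.

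The isometry $\mathsf R$ moves the center of $G_0$ by some distance $d_0>0$. Therefore $G_0\mathsf RG_0\mathsf RG_0$ consists of all orientation-preserving isometries that move this center by at most $2d_0$. It follows that the words are dense in $\mathrm{PGL}_2(\mathbb R)$.

There is a word $W_0$, safe at $x$, such that the forward $\mathsf S$-orbit of $W_0(x)$ avoids $1$. If the orbit of $x$ avoids $1$, take the empty word. If $\mathsf S^n(x)=1$, take $W_0=\mathsf R\mathsf S^n$. Then $W_0(x)=0=\mathsf S^2(1)$, and $\mathsf S$ has no periodic point on the real projective line.

The 2-jet of a Möbius map at $x$ can be prescribed. So the required inequalities define a nonempty open subset of $\mathrm{PGL}_2(\mathbb R)$. Choose a word $W_1$ with $W_1W_0$ in this set. Then $W_1\mathsf S^nW_0$ is in it for infinitely many $n$. The points $\mathsf S^nW_0(x)$ are distinct, and $W_1$ is unsafe at only finitely many points. One of these words is therefore safe at $x$. $\square$

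By compactness, finitely many words serve for all $x\in[-1,1]$, with uniform margins in safety and in the inequalities. They still serve if each letter has its own value of $\lambda$ sufficiently close to $3$. This requirement, together with spiraling, defines $\mathcal M$.

### 5.2 Proof of Theorem 5.1

*The strategy.* Let $C_0>2$ be a strict upper bound for $|W'|$ and $1/|W'|$ wherever one of these finitely many words is used. Suppose $|\omega_1|\le1$ and $0<|\omega_2|\le\varepsilon$, with $\varepsilon$ small.

Apply a word with $|W'|>2$ when $|\omega_2|<\varepsilon/C_0$, and one with $|W'|<\frac12$ otherwise. By (5.1), this keeps $|\omega_1|<1$ and $|\omega_2|\le\varepsilon$, and keeps $|\omega_2|$ bounded away from zero. Every move is permitted.

We can also choose the sign of each $\Theta_W$, and its size lies between $|\omega_2|$ and $C\varepsilon$. So in finitely many words we can bring the direction of the line, lifted to $\mathbb R$, within $C\varepsilon$ of any given value. On the way it stays within $C\varepsilon$ of the interval between its initial value and that value.

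Choose $0=s_0<s_1<\cdots\to\infty$ such that the oscillation of $\varphi$ on $[s_l,s_{l+1}]$ tends to zero, and choose small numbers $\varepsilon_l\to0$. In *stage* $l$, first apply returns, at least one, until $|\omega_2|\le\varepsilon_l$. Returns preserve $|\omega_1|\le1$ and do not turn the line. Then steer to within $C\varepsilon_l$ of $\varphi(s_{l+1})$.

Theorem 4.1 executes each finite word as accurately as we wish. We choose the accuracy after choosing the word, so that the strict inequalities above persist, and we choose the next word from the data actually obtained.

*The solution.* Start with an ejection of three active bodies, aimed at a fourth, with $|\omega_1|<1$ and $\omega_2\ne0$ small. Shift time so that it is collision-free on a short interval $(t_1,0]$. We construct ejections $\gamma^n$, collision-free on $(t_n,0]$, as follows.

Given $\gamma^n$, choose $T_n\in(t_n,t_n+2^{-n})$, below $T_{n-1}$ (with $T_0=0$), such that its configuration on $(t_n,T_n]$ stays within $2^{-n}$ of its collision configuration. Choose a closed ball $\mathcal B_n$ of states at time $0$, centered at the state of $\gamma^n$ and contained in the interior of $\mathcal B_{n-1}$ if $n>1$. Take it so small that its solutions are collision-free on $[T_n,0]$ and within $2^{-n}$ of $\gamma^n$ there.

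Now apply Theorem 4.1 with the target given by the strategy. For large $K$ we obtain $\gamma^{n+1}$ such that:

- its state at time $0$ is interior to $\mathcal B_n$;
- $|t_{n+1}-t_n|<T_n-t_n$;
- on $(t_{n+1},T_n]$ it lies within $2^{1-n}$ of the $n$th ideal flight.

Perturb it slightly so that it is aimed at its next target.

The times $T_n$ decrease to a finite limit $t_*$. A state in $\bigcap\mathcal B_n$ gives a solution that is collision-free on $(t_*,0]$. On $[T_{n+1},T_n]$ it lies within $2^{2-n}$ of the $n$th ideal flight.

*The asymptotics.* Let $e^{(n)},\omega^{(n)}$ be the data of that flight. With sufficient accuracy, $|e^{(n)}|^2|\omega_2^{(n)}|$ at least doubles at every move, while $\omega_2^{(n)}\to0$. Hence $|e^{(n)}|\to\infty$. The diameter of each configuration of the ideal flight is at least $|e^{(n)}|$, so $I\to\infty$ as $t\downarrow t_*$.

Ideal flights preserve the center of mass of the active bodies and the positions of the others. The errors are summable, so these stay bounded. The active bodies lie within $|\omega_2^{(n)}||e^{(n)}|+o(1)$ of the line of flight. Therefore all the bodies lie within $o(|e^{(n)}|)$ of that line, and
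$$\mathcal Q/I=\big(e^{(n)}/|e^{(n)}|\big)^2+o(1)\quad\text{on }[T_{n+1},T_n].$$

During stage $l$, the direction of flight differs by $o(1)$ from every value of $\varphi$ on $[s_l,s_{l+1}]$. Reverse time, put $t^*=-t_*$, and let $s$ map the time interval of stage $l$ onto $[s_l,s_{l+1}]$. This proves the theorem. $\square$

## 6. Conclusion and Questions

Collision singularities have finite spin [15], and the non-collision singularities of four bodies have a limiting line [13]. Theorem 5.1 shows that from five bodies on there is no such restriction. The limiting directions of the line may form a point, any closed arc, or the whole circle, and the line may revolve infinitely often in either sense.

Several questions remain open.

1. Does infinite spin occur for every choice of five positive masses? Theorem 4.1 needs only spiraling triples. Near equality of the masses is used to ensure spiraling and to apply Lemma 5.2.
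2. How large can $\delta_0$ be? Arbitrary turning angles would allow spinning configurations that stay far from collinear.
3. In space, can the direction of the long axis follow an arbitrary path on the sphere?

## Appendix A. The Euler Parabola

We prove Lemma 3.2. Write configurations near the parabola as $q(\sigma_E+\zeta\sigma_\perp)$ with $q,\zeta\in\mathbb C$. Use the true anomaly $f\in(-\pi,\pi)$ as time, and put $p=1+\cos f$, so that $r$ is proportional to $1/p$. As in [8], the linearized shape equation is
$$\zeta_1''-2\zeta_2'=\frac{2a+1}{p}\,\zeta_1,\qquad \zeta_2''+2\zeta_1'=\frac{1-a}{p}\,\zeta_2 .\tag{A.1}$$
It preserves the symplectic form
$$\Omega(\zeta,\tilde\zeta)=\zeta\cdot\tilde\zeta'-\zeta'\cdot\tilde\zeta-2(\zeta_1\tilde\zeta_2-\zeta_2\tilde\zeta_1).$$

The points $f=\pm\pi$ are regular singular, with exponents $k$, $1-k$ and $\frac12\pm i\omega_0$. Let $e_\pm$ be the Frobenius solution with exponent $k$ at $\pm\pi$. Its second component vanishes there to order at least $k+1$.

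Comparison of decay rates shows that the tangent line to $\mathcal C$ at $P$ is spanned by $e_-$. The tangent space to the stable manifold of the circle $E^+$ consists of the solutions bounded at $\pi$, that is, those with $\Omega(\zeta,e_+)=0$. So the transversality in Lemma 3.2 amounts to $\Omega(e_-,e_+)\ne0$.

### A.1 Transversality

We use monodromy, an idea that Tsygvintsev applied to the Lagrange parabola [14]. Let $\mathcal V$ be the complex solution space on the strip $|\operatorname{Re}f|<\pi$. Let $M_\pm$ be translation by $2\pi$, with continuation through the upper or lower half-plane.

We claim that $(M_\pm-1)^2=0$. At $f=+i\infty$, in the variable $e^{if}$, the system is Fuchsian. Its residue is diagonalizable with eigenvalues $-2,0,0,2$. Let $\mathcal V_2\subset\mathcal V_0\subset\mathcal V$ be the subspaces of decaying and of bounded solutions there. They have dimensions $1$ and $3$, and $\mathcal V_0$ is the $\Omega$-orthogonal complement of $\mathcal V_2$.

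The map $M_+$ acts trivially on the successive quotients. So $\mathfrak n=\log M_+$ is infinitesimally symplectic and maps $\mathcal V\to\mathcal V_0\to\mathcal V_2\to0$. For $v\notin\mathcal V_0$ we have $\mathfrak n^2v\in\mathcal V_2$ and
$$\Omega(\mathfrak n^2v,v)=-\Omega(\mathfrak nv,\mathfrak nv)=0 .$$
Hence $\mathfrak n^2v=0$. This proves the claim for $M_+$, and $M_-$ is treated in the same way.

Put $N_\pm=M_\pm-1$. The local monodromy at $\pi$ is $M=M_-^{-1}M_+$, and
$$M+M^{-1}=2-N_-N_+-N_+N_-$$
commutes with both $N_\pm$. Its eigenvalues are $2\cos2\pi k$ and $-2\cosh2\pi\omega_0$. Each is double, and they are distinct. The generalized eigenspace of the first is therefore a symplectic plane invariant under $M_\pm$. It contains $e_+$, and also $e_-$, which is proportional to $M_+e_+$.

Suppose $\Omega(e_-,e_+)=0$. Then $e_-$ is proportional to $e_+$, so $e_+$ is an eigenvector of both $M_\pm$. These maps are unipotent, so they fix $e_+$. Thus $e_+$ is single-valued and $2\pi$-periodic, $k$ is an integer, and $e_+$ is entire.

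By its growth at $\pm i\infty$, it is a trigonometric polynomial of degree at most two. Its second component has a zero of order at least $k+1\ge5$, so it vanishes identically. Then (A.1) forces $e_+=0$, a contradiction. Hence $\Sigma$ is a smooth disc transverse to $\mathcal C$.

### A.2 The rotation angle

Scale an orbit of $\Sigma$ so that $c=1$, and write
$$x=re^{i\theta}\frac{\sigma_E+\zeta\sigma_\perp}{\sqrt{1+|\zeta|^2}},\qquad df=\frac{dt}{r^2},\qquad \psi=r^{-1/2}.$$
Conservation of angular momentum, and the zero-energy identity $\frac{d^2}{dt^2}r^2=|\dot x|^2$, give the exact equations
$$\theta'=1-\frac{\zeta_1\zeta_2'-\zeta_2\zeta_1'}{1+|\zeta|^2},\qquad \psi''+\frac\psi4=-\frac{|\zeta'|^2\psi}{4(1+|\zeta|^2)^2}.$$

The variable $f$ ranges over an interval $(f_-,f_-+l)$, on which $\psi$ is concave and vanishes at both ends. Multiplying the second equation by $b=\sin(\pi(f-f_-)/l)$ and integrating gives
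$$\Big(\frac{4\pi^2}{l^2}-1\Big)\int\psi b\,df=\int\frac{|\zeta'|^2}{(1+|\zeta|^2)^2}\,\psi b\,df .$$

The homographic motions form the invariant set $\zeta\equiv0$, and the slowest shape exponent at either end has real part of size $\frac14$. So an orbit of $\Sigma$ at distance $\varepsilon$ from $P$ satisfies $|\zeta|+|d\zeta/d\tau|\le C\varepsilon r^{-1/5}$. Since $df=\psi\,d\tau$, this means
$$|\zeta|\le C\varepsilon\psi^{2/5},\qquad |\zeta'|\le C\varepsilon\psi^{-3/5}.$$

By concavity, $\psi$ is at least a constant times the distance to the endpoints. Dominated convergence therefore applies to the integrals for $l$ and for $\theta$. If the orbit leaves $P$ in the direction of a solution $\zeta$ of (A.1), we obtain
$$\Delta=2\pi-\varepsilon^2\int_{-\pi}^{\pi}\Big(\tfrac12p|\zeta'|^2+\zeta_1\zeta_2'-\zeta_2\zeta_1'\Big)df+o(\varepsilon^2),$$
uniformly in the direction. By (A.1), the integrand is the derivative of
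$$G=\tfrac12\sin f\,|\zeta'|^2-\tfrac12\tan\tfrac f2\,\big((2a+1)\zeta_1^2+(1-a)\zeta_2^2\big)+\tfrac12\,\zeta\cdot\zeta' .$$

A solution tangent to $\Sigma$ is bounded at both ends. With $t=\pi-|f|\to0$ it satisfies
$$\zeta_2=\operatorname{Re}\big(\alpha_\pm t^{1/2+i\omega_0}\big)+O(t^{3/2}),\qquad \zeta_1=O(t^{3/2}).$$
Substitution gives $G(\pm\pi)=\pm\frac12\omega_0^2|\alpha_\pm|^2$. Hence
$$\Delta=2\pi-\tfrac12\omega_0^2\big(|\alpha_-|^2+|\alpha_+|^2\big)\varepsilon^2+o(\varepsilon^2).$$

If $\alpha_-=0$, then $\zeta$ is a multiple of $e_-$. By A.1, $e_-$ is unbounded at $\pi$, so $\zeta=0$. The quadratic term is therefore negative definite, and Lemma 3.2 follows. $\square$

## Appendix B. Collinear Orbits

We prove Lemma 3.1 from McGehee's description [6] of the regularized collinear limit flow. It lives on a surface whose only rest points are the saddles $E^\pm$. The function $\nu$ is proper and strictly increases along nonconstant orbits. Each of the regions $\nu>\nu_0$ and $\nu<-\nu_0$ consists of two cylinders, one on each side of the Euler shape. In each cylinder only one pair can collide.

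**(a)** One branch of the unstable manifold of $E^+$ enters the cylinder belonging to our pair. It stays there and $\nu\to\infty$, so $r/t^{2/3}\to\infty$.

In this cylinder, $R$ and both distances to the outer body are comparable to $r$. Hence $-C/R^2\le\ddot R<0$, and $\dot R$ decreases to a limit $w\ge0$. If $w=0$, then $\dot R^2\le2C/R$ and $R=O(t^{2/3})$, a contradiction.

**(b)** On an escaping ejection with $H\le0$, the force function is bounded below by a positive constant. So for large times one fixed pair stays close. It must be our pair, since a close pair on a line collides when the third body is far away. Its energy tends to a negative limit. By (F), escaping is an open property and $w$ is continuous.

Up to scaling, the ejections with $H\le0$ on our side of the Euler shape form an arc. This arc joins the branch in (a) to the homothetic solution, which collapses again. Scale its members to the given energy $H<0$, and take the maximal subarc of escaping solutions adjacent to the branch in (a). At that end $w\to\infty$.

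Suppose $w\ge w_0>0$ throughout the subarc. By concavity, $\dot R\ge w_0$ at all times. The solution at the other end then has no further triple collision. It has no collision with the outer body either, since on a line such a collision persists under perturbation. So it is escaping, which contradicts maximality.

Thus $w$ takes all positive values. A suitable compact subarc gives (b), and it is parametrized by $\xi$ when $r_0$ is small.

**(c)** Modulo scaling, the phase, the condition $|E|R=R_0$ and the energy determine the incoming state. For large $R_0$ these states form a circle transverse to the flow. It goes once around the cylinder in $\nu<-\nu_0$ that contains $\Gamma$.

The collision states form a line along this cylinder, which orbits cross transversally and always in the same direction. Choose a level $\nu=\nu_1<-\nu_0$ that $\Gamma$ reaches after its last collision. Every orbit from the circle reaches this level.

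On the universal cover of the cylinder, orbits keep their order. So $\lfloor\Phi/\pi\rfloor$ plus the number of collisions up to this level is nondecreasing in the initial phase $\Phi$. At $\Phi_*$ it equals $n_\Gamma$. $\square$
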